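# The metric of an orbit space determines its smooth structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The transfer principle for spectral functions says that regularity passes between a symmetric function on $\mathbb R^n$ and the associated function of symmetric matrices. We prove that it holds whenever two orbit spaces are isometric. Every isometry between orbit spaces, or between leaf spaces of closed singular Riemannian foliations, preserves smooth functions and basic differential forms. This answers questions of Alexandrino and Lytchak from 2011. Such an isometry also preserves each class $C^k$ and $C^{k,\alpha}$, with no loss of derivatives, and we describe these classes in metric terms. Consequently, representations with isometric orbit spaces have isomorphic algebras of invariants, and identifiability and $C^p$ partial smoothness transfer between them.

## 1. Introduction

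Daniilidis, Drusvyatskiy and Lewis [DDL] showed that smooth manifolds, identifiable sets and $C^\infty$ partial smoothness pass between permutation-invariant objects on $\mathbb R^n$ and orthogonally invariant objects on symmetric matrices. They obtained the analogue for singular values, but left open there the case of $C^p$ partial smoothness with $p<\infty$.

In both situations the two orbit spaces are isometric. Is this alone enough for a transfer principle? The central issue is smoothness. Alexandrino and Lytchak asked whether every isometry between orbit spaces is a diffeomorphism [AL, Question 1.1]. They also asked whether it preserves basic forms, both for group actions and for singular Riemannian foliations [AL, Questions 2.2 and 3.3]. We answer all three questions affirmatively.

### Setting

A *singular Riemannian foliation* is a partition of a smooth Riemannian manifold into connected injectively immersed submanifolds, the *leaves*, with two properties:

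- smooth vector fields tangent to the leaves span the tangent spaces of the leaves;
- a geodesic perpendicular to one leaf is perpendicular to every leaf it meets.

Vectors and geodesics perpendicular to leaves are *horizontal*. Functions constant on leaves are *basic*.

By a *quotient map* $\pi:M\to X$ we mean a map from a complete connected Riemannian manifold onto a metric space such that:

- closed balls map onto closed balls of the same radius;
- the fibres are submanifolds whose components form a singular Riemannian foliation.

The main examples are $M\to M/G$ for a closed group $G$ of isometries, and $M\to M/\mathcal F$ for a singular Riemannian foliation with closed leaves. For use in inductions we also allow $M=S^0$.

Over an open dense subset $X_0\subset X$, the map $\pi$ is a Riemannian submersion. A *basic form* is a smooth form on $X_0$ whose pull-back extends smoothly to $M$. We identify it with this extension. The same definition applies over open subsets of $X$, and by continuity it does not depend on the choice of $X_0$.

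### Results

**Theorem A.** Let $\pi_1:M_1\to X$ and $\pi_2:M_2\to X$ be quotient maps onto the same metric space. Let $\pi_1(p_1)=\pi_2(p_2)$ and $\varphi:X\to\mathbb R$.

1. For $0\le k\le\infty$, the function $\varphi\circ\pi_1$ is $C^k$ near $p_1$ if and only if $\varphi\circ\pi_2$ is $C^k$ near $p_2$. The same holds for $C^{k,\alpha}$ with $k<\infty$ and $0<\alpha\le1$.
2. The maps $\pi_1$ and $\pi_2$ define the same basic forms over every open subset of $X$.
3. If both are orbit maps of real-analytic Riemannian manifolds, statement 1 also holds for real-analyticity.

Part 1 follows from an intrinsic criterion. A *modulus* is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. For a function $h$ on a convex open set $B$, put
$$\|h\|_{k,\omega;B}=\max_{j\le k}\sup_B|D^jh|+\sup_{x\ne x'}\frac{|D^kh(x)-D^kh(x')|}{\omega(|x-x'|)},$$
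with value $\infty$ if $h$ is not $C^k$. For a basic function $f$ on an open set $U$, put
$$[f]_{k,\omega;U}=\sup_U|f|+\sup_\gamma\|f\circ\gamma\|_{k,\omega;I}.$$
Here $\gamma:I\to U$ runs over unit-speed horizontal geodesics defined on open intervals of length at most one.

**Theorem B.** Let $f$ be a continuous basic function of any singular Riemannian foliation. Then $f$ is locally of class $C^{k,\omega}$ if and only if every point has a neighbourhood $U$ with $[f]_{k,\omega;U}<\infty$.

Projections of horizontal geodesics depend only on the metric of $X$ (Lemma 1). So Theorem B reconstructs the $C^k$ structure of $X$ from its metric.

**Corollary C.** Let $G_i\subset O(V_i)$ be compact groups. The spaces $V_1/G_1$ and $V_2/G_2$ are isometric if and only if there is an isomorphism of graded algebras
$$\mathbb R[V_1]^{G_1}\longrightarrow\mathbb R[V_2]^{G_2}$$
that preserves the pairing $(P,Q)\mapsto\langle\nabla P,\nabla Q\rangle$.

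**Corollary D.** Let $\pi_i:V_i\to X$ be the orbit maps of two orthogonal representations of compact groups. Let $\varphi:X\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous and let $A\subset X$. Put $f_i=\varphi\circ\pi_i$ and $A_i=\pi_i^{-1}(A)$. Let $\bar x_1,\bar x_2$ lie over a point of $A$ where $\varphi$ is finite, and let $2\le p\le\infty$. Each of the following holds for $i=1$ if and only if it holds for $i=2$:

1. $A_i$ is a $C^p$ manifold near $\bar x_i$.
2. $A_i$ is identifiable for $f_i$ at $\bar x_i$ for the subgradient $\bar v_i$, where $\bar v_1$ and $\bar v_2$ correspond as in Section 7.
3. $f_i$ is $C^p$-partly smooth at $\bar x_i$ relative to $A_i$.

The case of singular values answers the question in [DDL, Section 5].

### Previous results

When $X$ is a manifold, the $C^\infty$ case of Theorem A is the Myers–Steenrod theorem. For particular isometries it is given by the restriction theorems of Chevalley and of Luna and Richardson [LR]. Basic forms of polar actions and polar foliations were treated by Michor [Mi] and by Alexandrino and Gorodski [AG]. To my knowledge, the best general results were the following.

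- Alexandrino and Lytchak [AL] treated functions and forms when $X$ is an orbifold. They also treated functions for group actions with $\dim X\le3$.
- Alexandrino and Radeschi [AR1] proved that smooth functions are preserved if $X$ has no boundary, or if the isometry preserves the codimension of the leaves. For an arbitrary isometry they showed that smooth functions pull back to $C^1$ functions. They treated isometric flows in [AR2].
- For symmetric matrices, the transfer of finite differentiability is due to Ball [Ba], Sylvester [Sy] and Šilhavý [Si].

The method of [AR1] requires the two Laplacians to agree on basic functions. This already fails for the eigenvalue map. Moreover, representations of different dimensions can have the same orbit space only if it has boundary [GL, Proposition 1.1].

Our key step is Lemma 2. If a function is polynomial along the normal lines of a submanifold, its derivatives are rational along those lines. The poles are real, because shape operators are symmetric. Smoothness along the real line therefore removes all of them.

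## 2. Preliminaries

We use three standard facts. See [Mo, Chapter 6], [LT, Sections 2.1–2.3], [AR1, Section 3] and [MR, Section 3.2]. For group actions they follow from the slice theorem.

**(F1) Tangent cones.** Let $\pi:M\to X$ be a quotient map, let $x=\pi(p)$, and let $N$ be the normal space of the fibre at $p$. The differential of $\pi$ is a quotient map $\sigma:N\to T_xX$ onto the metric tangent cone. It preserves norms and commutes with positive dilations. It restricts to a quotient map from the unit sphere of $N$ onto the space of directions $\Sigma_x$.

Shortest paths from $x$ define a homeomorphism $\exp_x$ from a small ball about the vertex onto a ball about $x$, and $\pi\circ\exp_p=\exp_x\circ\,\sigma$ near $0$. For a group action, the fibres of $\sigma$ are the orbits of the isotropy group $G_p$.

**(F2) Local models.** Each point $p$ of a singular Riemannian foliation has a chart, sending $p$ to $0$, in which the foliation is the restriction of a *model foliation* of a vector space $V$. This means a singular Riemannian foliation, for some inner product, with subspaces $T\subset E\subset V$ such that:

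- positive dilations and translations by $E$ permute the leaves;
- translations by $T$ preserve each leaf;
- the leaves through points of $E$ are translates of $T$, and all other leaves have larger dimension.

**(F3) Regular leaves.** On a connected manifold, the leaves of maximal dimension fill an open dense set.

In a model chart, $(a,v)\mapsto a+\exp_p v$ is a local diffeomorphism $T\times N\to M$ at the origin. In these coordinates
$$\pi(a,v)=\exp_x\sigma(v).\tag{1}$$

The next lemma is due to Mendes and Radeschi [MR, Section 3.4]. We include the short argument.

**Lemma 1.** Let $\pi_i:M_i\to X$ be quotient maps. Let $\gamma_i$ be horizontal geodesics starting over the same point, with $\sigma_1(\gamma_1'(0))=\sigma_2(\gamma_2'(0))$. Then $\pi_1\gamma_1=\pi_2\gamma_2$ on $\mathbb R$.

*Proof.* Use induction on $\dim M_1$. It suffices to show, for unit horizontal vectors over any common point $x$, that
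$$\sigma_1(u_1)=\sigma_2(u_2)\quad\Longrightarrow\quad\sigma_1(-u_1)=\sigma_2(-u_2).$$
Indeed, by (F1) the two curves then agree near $0$, and agreement on an interval extends past its endpoints.

The implication is trivial if $\Sigma_x$ is a point. If $\Sigma_x$ is disconnected, both unit spheres are $S^0$ and map bijectively onto it, so the implication holds again. Otherwise, lift a nonconstant shortest path of $\Sigma_x$ starting at $\sigma_i(u_i)$ to horizontal great circles starting at $u_i$. By induction their projections agree at all times. After half a period the circles reach $-u_i$. ∎

## 3. Polynomials along normal lines

Let $L$ be a submanifold of a Euclidean space $V$, and let $O$ be an open subset of its normal bundle. Define
$$e_t:O\to V,\qquad e_t(x,v)=x+tv.$$
A family of forms on $O$ is *polynomial in $t$* if it is a finite sum $\sum t^j\theta_j$ with smooth forms $\theta_j$.

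**Lemma 2.** Let $U\subset V$ be an open set containing $e_t(O)$ for all real $t$. Let $\alpha$ be a smooth differential form on $U$, possibly of degree zero, such that $e_t^*\alpha$ is polynomial in $t$. Let $h$ be a coefficient of $\alpha$ in linear coordinates.

(a) For every multi-index $\mu$, the function $(\partial^\mu h)\circ e_t$ is polynomial in $t$.

(b) Suppose also that $U$ is a cone and that $h$ is positively homogeneous of integer degree $j\ge0$. If $(x,v)\in O$ and $v\in U$, then $D^{j+1}h(x)=0$.

*Proof.* Fix $\xi=(x,v)\in O$. The normal connection identifies $T_\xi O$ with $T_xL\oplus(T_xL)^\perp=V$. The differential of $e_t$ at $\xi$ is then
$$J_t=(I-tS_v)\oplus tI,\tag{2}$$
where $S_v$ is the shape operator. Since $S_v$ is symmetric, $J_t^{-1}$ is diagonal in a fixed basis. Its entries are $t^{-1}$ and $(1-t\kappa)^{-1}$ with $\kappa$ real. So it is rational in $t$, has only real poles, and is bounded at infinity.

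For all but finitely many real $t$,
$$\alpha_{e_t(\xi)}=(J_t^{-1})^*(e_t^*\alpha)_\xi .$$
Hence $h(e_t(\xi))$ agrees with a rational function of $t$ that has only real poles. It is continuous on $\mathbb R$, so it is a polynomial. Its degree is at most the degree in $t$ of $e_t^*\alpha$. By interpolation, its coefficients are smooth in $\xi$.

It follows that $e_t^*(dh)=d(h\circ e_t)$ is polynomial in $t$. Applying the same argument to $dh$ and iterating proves (a).

For (b), let $|\mu|=j+1$. For $t>0$, homogeneity gives
$$\partial^\mu h(x+tv)=t^{-1}\,\partial^\mu h(v+x/t).$$
This tends to $0$ as $t\to\infty$. By (a) the left side is a polynomial in $t$, so it vanishes identically. ∎

## 4. Smooth functions and forms

We prove Theorem A(2). Its degree-zero case already answers [AL, Question 1.1].

We prove the statement more generally for the maps
$$\mathrm{id}\times\pi_i:\mathbb R^m\times M_i\to\mathbb R^m\times X,$$
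for all $m$ at once, by induction on $\dim M_1$. It suffices to show that a form that is basic for the first map is basic for the second. This is trivial if $\dim X=0$, so assume $\dim X\ge1$.

**Step 1: reduction to cones.** The statement is local. By (1) we may replace $\pi_i$ by $\sigma_i:N_i\to K$, where $K=T_xX$. Write points of $\mathbb R^m\times N_i$ as $(y,w)$. After multiplying by a cutoff function of $y$ and $|w|^2$, we may assume that our form is smooth on all of $\mathbb R^m\times N_1$.

Let $K_0\subset K$ be an open dense cone, not containing the vertex, over which both $\sigma_i$ are Riemannian submersions. Let $\mathcal B$ be the space of smooth $r$-forms on $\mathbb R^m\times N_1$ that are pull-backs over $\mathbb R^m\times K_0$. Being a pull-back is a closed condition, so $\mathcal B$ is a Fréchet space in the $C^\infty$ topology.

For $\alpha\in\mathcal B$, let $\mathcal T\alpha$ be the corresponding form on the dense set $\mathbb R^m\times\sigma_2^{-1}(K_0)$. Polar coordinates identify $\mathbb R^m\times(N_i\setminus0)$ with $\mathbb R^{m+1}\times S_i$, where $S_i$ is the unit sphere of $N_i$. The maps $S_i\to\Sigma_x$ are quotient maps and $\dim S_1<\dim M_1$. By induction, $\mathcal T\alpha$ extends smoothly to $\mathbb R^m\times(N_2\setminus0)$.

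The resulting linear map
$$\mathcal T:\mathcal B\to\Omega^r\bigl(\mathbb R^m\times(N_2\setminus0)\bigr)$$
has closed graph, as one sees by evaluating at points over $K_0$. It is therefore continuous. It commutes with pull-back by $h_\delta(y,w)=(y,\delta w)$ for $\delta>0$.

**Step 2: polynomial forms.** Let $\beta$ be a basic form on $N_1$ whose coefficients are homogeneous polynomials of degree $j$. The coefficients of $\mathcal T\beta$ are smooth on $N_2\setminus0$ and homogeneous of degree $j$. We claim that they are polynomials.

Suppose first that $\dim K=1$. Either $K=\mathbb R$ and both $\sigma_i$ are isometries, or $K=[0,\infty)$ and $\sigma_i(w)=|w|$. In the second case $\beta$ is a multiple of $|w|^{2l}$ or of $d(|w|^{2l})$ for an integer $l\ge0$. The claim holds in both cases.

Now let $\dim K\ge2$, and take $z\in\sigma_2^{-1}(K_0)$. The horizontal space at $z$ has dimension $\dim K$, so it contains a vector $v$ independent of $z$. Let $L$ be the fibre through $z$. Choose a neighbourhood $O$ of $(z,v)$ in its normal bundle such that all the lines $t\mapsto e_t(\xi)$, $\xi\in O$, miss the origin.

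Fix $z_1\in N_1$ over $\sigma_2(z)$. For $\xi=(z',v')\in O$, let $v_1(\xi)$ be the horizontal lift at $z_1$ of $d\sigma_2(v')$. It depends smoothly on $\xi$. Put $\tilde e_t(\xi)=z_1+tv_1(\xi)$. By Lemma 1, $\sigma_1\tilde e_t=\sigma_2e_t$ for all $t$. Hence
$$e_t^*(\mathcal T\beta)=\tilde e_t^{\,*}\beta\tag{3}$$
at every $(t,\xi)$ with $\sigma_2e_t(\xi)\in K_0$.

These pairs are dense, because by (2) the map $e_t$ is a local diffeomorphism at $\xi$ for all but finitely many $t$. So (3) holds everywhere. Its right side is polynomial in $t$.

Lemma 2(b), with $U=N_2\setminus0$, shows that all derivatives of order $j+1$ of the coefficients of $\mathcal T\beta$ vanish at $z$. Such points $z$ are dense, and $N_2\setminus0$ is connected. This proves the claim.

**Step 3: the remainder.** Let $\alpha\in\mathcal B$ and let $D>r$ be an integer. Taylor's formula in $\delta$ gives
$$h_\delta^*\alpha=\sum_{d<D}\delta^d\alpha_d+\delta^DR_\delta ,$$
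where $\{R_\delta:0<\delta\le1\}$ is bounded in the $C^\infty$ topology. Since $\mathcal B$ is closed, the forms $\alpha_d$ and $R_\delta$ lie in $\mathcal B$. Also $h_\delta^*\alpha_d=\delta^d\alpha_d$.

For fixed $y$, the coefficient of each $dy_I$ in $\alpha_d$ lies in a finite-dimensional space of homogeneous polynomial basic forms on $N_1$. Thus $\alpha_d$ is a finite sum of terms $\theta\wedge\beta$, with $\theta$ a smooth form on $\mathbb R^m$ and $\beta$ as in Step 2. So $\mathcal T\alpha_d$ is smooth on $\mathbb R^m\times N_2$.

Put $\rho=\alpha-\sum_{d<D}\alpha_d$. Then $\delta^{-D}h_\delta^*\mathcal T\rho=\mathcal TR_\delta$, and this family is bounded because $\mathcal T$ is continuous. Evaluate it and its derivatives on $|w|=1$. We find that the derivatives of order $l$ of the coefficients of $\mathcal T\rho$ are
$$O(|w|^{D-r-l})\qquad\text{as }w\to0,$$
locally uniformly in $y$. So $\mathcal T\rho$, extended by zero, is of class $C^{D-r-1}$. As $D$ is arbitrary, $\mathcal T\alpha$ extends smoothly. ∎

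## 5. Proof of Theorem B

The "only if" part is the chain rule. For the converse we need two lemmas. Call a metric *adapted* to a foliation if it makes it a singular Riemannian foliation.

**Lemma 3.** If adapted metrics $g_\varepsilon$ converge to a metric $g$ in $C^\infty_{\rm loc}$, then $g$ is adapted. Each unit-speed horizontal $g$-geodesic is a locally uniform limit of unit-speed horizontal $g_\varepsilon$-geodesics.

*Proof.* Take a $g$-unit vector normal to a leaf, project it to the $g_\varepsilon$-normal space, and normalize. The resulting geodesics converge in $C^1_{\rm loc}$. Orthogonality to each smooth vector field tangent to the leaves passes to the limit. ∎

**Lemma 4.** Consider a model foliation of $V$ with any adapted inner product. Let $q$ be continuous, basic, positively homogeneous of integer degree $j\ge0$, and smooth off $E$. If $q$ is a polynomial of degree at most $j$ on every horizontal line, then $q$ is a polynomial.

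*Proof.* Write $V=T\oplus Z\oplus W$ orthogonally, with $E=T\oplus Z$. Lines leaving $E$ perpendicularly to $T$ are horizontal. So the horizontal space $H_x$ at $x=(a,z,w)$ satisfies
$$Z\oplus\mathbb Rw\subset H_x\subset Z\oplus W.$$
In particular, all lines in a subspace $Z\oplus\mathbb Rw$ are horizontal. By interpolation in each variable, $q$ is a polynomial on each such subspace. Since $q$ is $T$-invariant, this settles the case $W=0$.

If $W\ne0$, then $\dim W\ge2$, because leaves off $E$ have dimension greater than $\dim T$.

Suppose $H_x=Z\oplus\mathbb Rw$ at some $x\notin E$. By (F3) this holds on a dense set. By continuity, $dq$ then annihilates $T\oplus(W\cap w^\perp)$ everywhere off $E$. Thus $q$ depends only on $z$ and $|w|$. On $Z\oplus\mathbb Rw$ it is a polynomial that is even in the last variable. Hence $q$ is a polynomial in $z$ and $|w|^2$.

Otherwise each $x\notin E$ has a horizontal vector $v$ whose $W$-component is independent of $w$. Then $v\notin E$. The line $x+tv$ misses $E$, and so do the nearby normal lines of the leaf through $x$. Lemma 2(b), with $U=V\setminus E$, gives $D^{j+1}q(x)=0$. Since $V\setminus E$ is connected and dense, $q$ is a polynomial. ∎

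Theorem B follows from the next estimate. A superscript on $[f]$ indicates the metric.

**Proposition 5.** Let $M\subset\mathbb R^n$ be open and foliated. Let $\mathcal G$ be a set of adapted metrics that is compact in $C^\infty_{\rm loc}$. For each $p\in M$ and $k\ge0$ there are a ball $B$ about $p$ and a constant $C$ such that
$$\|f\|_{k,\omega;B}\le C\,[f]^g_{k,\omega;M}$$
for all $g\in\mathcal G$, all moduli $\omega$, and all continuous basic functions $f$.

*Proof.* Every modulus satisfies $\omega(t)\ge t$ for $t\le1$, and $\omega(ct)\le c\,\omega(t)$ for $c\ge1$. The statement is therefore invariant under changes of coordinates.

Fix $n$. We use downward induction on the dimension of the leaf through $p$, for all foliations, families $\mathcal G$ and integers $k$ at once.

Pass to a model chart. After a dilation it contains the closed unit ball, and we may replace $M$ by the open unit ball $B_1$. The induction hypothesis applies at all points off $E$. We use it only there, so no separate base case is needed.

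Assume $[f]^g_{k,\omega;B_1}\le1$. Constants below are independent of $f$, $g$, $\omega$ and the points chosen.

**Step 1: expansion at points of $E$.** We show that for each $y\in E$ with $|y|\le1/8$ there is a basic polynomial $P_y$, of degree at most $k$ and with bounded coefficients, such that
$$|f(x)-P_y(x)|\le C|x-y|^k\omega(|x-y|)\qquad(x\in B_1).\tag{4}$$

Let $N$ be the $g(y)$-orthogonal complement of $T$, and let $\Pi$ be the projection onto $N$ along $T$. By the inverse function theorem, for small $x$ there is $v(x)\in N$ with
$$\exp_yv(x)-(y+x)\in T,\qquad v(x)=\Pi x+O(|x|^2).$$
This is uniform in $g$ and $y$, by compactness. Every basic function $u$ then satisfies
$$u(y+x)=u(\exp_yv(x)).\tag{5}$$

We construct basic polynomials $q_0,\dots,q_k$ with bounded coefficients, where $q_j$ is homogeneous of degree $j$. We require that, along every horizontal geodesic starting at $y$, the function
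$$u_j=f-\sum_{i<j}q_i(\,\cdot-y)$$
has vanishing derivatives of all orders less than $j$ at time $0$.

Suppose $j\le k$ and $q_0,\dots,q_{j-1}$ are given. Then $u_j$ is basic and $[u_j]^g_{k,\omega;B_1}\le C$. For $v\in N$ put
$$a(v)=\frac1{j!}\frac{d^j}{dt^j}\Big|_{t=0}u_j(\exp_ytv).$$
This function is homogeneous of degree $j$, and $|a(v)|\le C|v|^j$. Taylor's formula in one variable gives
$$|u_j(\exp_yv)-a(v)|\le C|v|^j\omega(|v|)$$
for small $v$. So $a$ is the locally uniform limit of $\varepsilon^{-j}u_j(\exp_y\varepsilon v)$, and is continuous. By (5),
$$\varepsilon^{-j}u_j(y+\varepsilon x)\longrightarrow q_j(x):=a(\Pi x)$$
locally uniformly on $V$. The limit is continuous, homogeneous of degree $j$, and basic.

The adapted metrics $x\mapsto g(y+\varepsilon x)$ converge to the constant metric $g(y)$. By Lemma 3, $g(y)$ is adapted, and each of its unit-speed horizontal lines is a limit of unit-speed horizontal geodesics $\gamma_\varepsilon$ of these metrics. The curve $s\mapsto y+\varepsilon\gamma_\varepsilon(s/\varepsilon)$ is a unit-speed horizontal $g$-geodesic. Hence, on an interval of length $\ell$, the $j$-th derivative of
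$$t\mapsto\varepsilon^{-j}u_j(y+\varepsilon\gamma_\varepsilon(t))$$
oscillates by at most $C\omega(\varepsilon\ell)$, which tends to $0$. It follows that $q_j$ is a polynomial of degree at most $j$ on every horizontal line.

Since $q_j$ is locally bounded, its derivatives of every order along horizontal lines are locally bounded. By the induction hypothesis, $q_j$ is smooth off $E$. By Lemma 4 it is a polynomial. The bound on $a$ bounds its coefficients.

Finally, $q_j(\exp_ytv-y)=t^ja(v)+O(t^{j+1})$, so $u_{j+1}$ has the required vanishing derivatives. This completes the construction.

Put $P_y=\sum_{j\le k}q_j(\,\cdot-y)$. Taylor's formula for $u_{k+1}$, together with (5), gives (4) in a ball of uniform size about $y$. Elsewhere (4) follows from boundedness.

**Step 2: estimates off $E$.** For $g\in\mathcal G$, $y\in E$ with $|y|\le1/8$, and $0\le\delta\le1/8$, define a metric on $B_3$ by
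$$g_{y,\delta}(\xi)=g(y+\delta\xi).$$
These metrics form a compact family. They are adapted, by (F2) and Lemma 3.

Apply the induction hypothesis to this family at the points of the unit sphere of $E^\perp$. By compactness of the sphere there is $\eta>0$ such that
$$\|u\|_{k,\omega';B_\eta(e)}\le C\,[u]^{g_{y,\delta}}_{k,\omega';B_2}\tag{6}$$
for all unit vectors $e\in E^\perp$, all moduli $\omega'$, and all continuous basic $u$.

Write $x\in B_{1/8}\setminus E$ as $x=y+\delta e$, with $y\in E$, $\delta>0$ and $e$ as above. Put
$$u(\xi)=\frac{(f-P_y)(y+\delta\xi)}{\delta^k\omega(\delta)},\qquad \omega'(t)=\frac{\omega(\delta t)}{\omega(\delta)}.$$
Then $u$ is basic, and $|u|\le C$ on $B_3$ by (4). Along unit-speed horizontal $g_{y,\delta}$-geodesics, its $k$-th derivative has modulus of continuity $C\omega'$.

A unit-speed geodesic through a point of $B_2$ stays in $B_3$ for a uniform time. On this interval the Taylor polynomial of degree $k$ of $u$ along the geodesic is bounded, so its coefficients are bounded. Thus the right side of (6) is at most $C$.

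Scaling back, $f$ is $C^k$ on $B_{\eta\delta}(x)$, and
$$|D^j(f-P_y)(x)|\le C\delta^{k-j}\omega(\delta)\qquad(j\le k),\tag{7}$$
$$|D^kf(x')-D^kf(x)|\le C\omega(|x'-x|)\qquad(|x'-x|<\eta\delta).\tag{8}$$

**Step 3: gluing.** For $x\in B_{1/8}\setminus E$, let $P_x$ be the Taylor polynomial of degree $k$ of $f$ at $x$. Its coefficients are bounded, by (7). We claim that for all $x\in B_{1/8}$ and $x'\in B_1$,
$$|f(x')-P_x(x')|\le Cr^k\omega(r),\qquad r=|x'-x|.\tag{9}$$

For $x\in E$ this is (4). For $x\notin E$ and $r<\eta\delta$ it follows from (8). For $r\ge\eta\delta$, estimates (4) and (7) bound the left side by
$$C(r+\delta)^k\omega(r+\delta)+C\sum_{j\le k}\delta^{k-j}\omega(\delta)\,r^j\le C'r^k\omega(r).$$

We finish with the standard converse of Taylor's theorem. Let $x,x'\in B_{1/8}$ be at distance $r$. By (9), $|P_x-P_{x'}|\le Cr^k\omega(r)$ on $B_r(x')$. Equivalence of norms on polynomials gives
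$$|D^j(P_x-P_{x'})(x')|\le Cr^{k-j}\omega(r)\qquad(j\le k).$$
So the bounded functions $F_j(x)=(D^jP_x)(x)$ satisfy $F_0=f$ and $DF_j=F_{j+1}$ for $j<k$, and $F_k$ has modulus of continuity $C\omega$. ∎

## 6. Proofs of Theorem A(1), Theorem A(3) and Corollary C

**Theorem A(1).** A $C^k$ function is locally $C^{k,\omega}$ for some modulus $\omega$. So it suffices to transfer $C^{k,\omega}$.

Suppose $\varphi\circ\pi_1$ is of this class near the closed ball of radius $3r$ about $p_1$. Take $r$ so small that geodesic segments in $U=B_r(p_2)$ have length at most $2r$. Since $\pi_1$ is open, $\varphi\circ\pi_2$ is continuous on $U$.

Let $\gamma_2$ be a unit-speed horizontal geodesic in $U$. Lift one point of $\pi_2\gamma_2$ to $B_r(p_1)$. By (F1) and Lemma 1, there is a unit-speed horizontal geodesic $\gamma_1$ through this lift with $\pi_1\gamma_1=\pi_2\gamma_2$. It stays in $B_{3r}(p_1)$. Hence $[\varphi\circ\pi_2]_{k,\omega;U}<\infty$, and Theorem B applies. ∎

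**Theorem A(3).** Expand $\varphi\circ\pi_1\circ\exp_{p_1}=\sum P_j$ near $0\in N_1$. Here $P_j$ is an invariant homogeneous polynomial of degree $j$, and $|P_j|\le CR^j$ on the unit sphere.

By Section 4, $Q_j=\mathcal TP_j$ is a homogeneous polynomial on $N_2$, and it satisfies the same bound. Polarization gives $|Q_j(z)|\le C(2eR|z|)^j$ for complex $z$. So $\varphi\circ\pi_2\circ\exp_{p_2}=\sum Q_j$ is analytic near $0\in N_2$.

The map $(g,v)\mapsto g\exp_{p_2}v$ is an analytic submersion at $(1,0)$. Therefore $\varphi\circ\pi_2$ is analytic near $p_2$. ∎

**Corollary C.** Suppose the orbit spaces are identified by an isometry, and let $\pi_1(0)=\pi_2(a)$. The function $|x|^2$ on $V_1$ corresponds to
$$\operatorname{dist}(x,G_2a)^2=|x|^2+|a|^2-2\max_{g\in G_2}\langle x,ga\rangle ,$$
which is therefore smooth. Differentiability at $0$ forces $G_2a=\{a\}$. After a translation we may assume $a=0$.

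Both representations now induce the same dilations of $X$, since these are determined by the shortest paths from the vertex. A smooth homogeneous function is a polynomial, so Theorem A gives a graded isomorphism. It preserves the pairing because $|\nabla P|$ is the pointwise Lipschitz constant of $P$, which can be computed in $X$.

Conversely, let $\Psi$ be such an isomorphism, and let $P=(P_1,\dots,P_l)$ generate $\mathbb R[V_1]^{G_1}$. By Procesi and Schwarz [PS], $P(V_1)$ is the set of real points that satisfy the relations among the $P_i$ and at which the matrix $(\langle\nabla P_i,\nabla P_j\rangle)$, expressed in the generators, is positive semidefinite. Hence $P(V_1)=(\Psi P)(V_2)$. Since invariants separate orbits, $\Psi$ is induced by a bijection of orbit spaces.

The quadratic form $R=\Psi(|x|^2)$ satisfies $\langle\nabla R,\nabla F\rangle=2(\deg F)F$ for all homogeneous invariants $F$. Taking $F=|x|^2$ gives $R=|x|^2$. So the bijection preserves norms.

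Finally, take two orbits in a ball centred at $0$. Their distance is the supremum of the difference of the values of $F$ on them, over invariant polynomials $F$ with $|\nabla F|\le1$ on that ball. To see this, mollify the distance to one orbit, approximate in $C^1$ by polynomials, and average over the group. So the bijection is an isometry. ∎

## 7. Proof of Corollary D

We use the definitions of [DDL]. A vector $v$ is a *proximal subgradient* of $f$ at $x$, written $v\in\partial_Pf(x)$, if $f(x)$ is finite and, for some $\rho,\varepsilon>0$,
$$f(x')\ge f(x)+\langle v,x'-x\rangle-\tfrac\rho2|x'-x|^2\qquad(|x'-x|<\varepsilon).\tag{10}$$
The subdifferential $\partial f(x)$ consists of the limits of vectors $v_n\in\partial_Pf(x_n)$ with $(x_n,f(x_n))\to(x,f(x))$ [RW, Chapter 8].

The function $f$ is *prox-regular* at $\bar x$ if, for each $\bar v\in\partial f(\bar x)$, inequality (10) holds with fixed $\rho,\varepsilon$ for all $(x,v)$ near $(\bar x,\bar v)$ such that $v\in\partial f(x)$ and $f(x)<f(\bar x)+\varepsilon$.

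A set $A$ is *identifiable* at $\bar x$ for $\bar v$ if $x_n\in A$ eventually, whenever $v_n\in\partial f(x_n)$ and $(x_n,f(x_n),v_n)\to(\bar x,f(\bar x),\bar v)$.

The function $f$ is *$C^p$-partly smooth* at $\bar x$ relative to $A$ if:

- (i) $A$ is a $C^p$ manifold and $f|_A$ is $C^p$ near $\bar x$;
- (ii) $f$ is prox-regular at $\bar x$;
- (iii) the affine span of $\partial f(\bar x)$ is a translate of the normal space $\nu_{\bar x}A$;
- (iv) the set-valued map $\partial f|_A$ is continuous at $\bar x$.

**Manifolds and condition (i).** Following [DDL], we use the squared distance. By Poly and Raby [PR], for $p\ge2$ a closed set is a $C^p$ manifold near one of its points if and only if its squared distance function is $C^p$ near that point. Local closedness passes between $A$ and $A_i$, and
$$\operatorname{dist}(\cdot,A_i)=\operatorname{dist}(\cdot,A)\circ\pi_i .$$
So statement 1 follows from Theorem A.

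Suppose $f_1|_{A_1}$ is $C^p$ near $\bar x_1$. A partition of unity and averaging over $G_1$ give an invariant $C^p$ function that agrees with $f_1$ on $A_1$ near the orbit of $\bar x_1$. Theorem A transfers this function. Hence (i) transfers.

**Corresponding vectors.** Let $H_i\subset V_i\times V_i$ be the closed set of pairs $(x,v)$ with $v$ horizontal at $x$. Say that $(x_1,v_1)\in H_1$ and $(x_2,v_2)\in H_2$ *correspond* if
$$\pi_1(x_1+tv_1)=\pi_2(x_2+tv_2)\qquad\text{for all }t\in\mathbb R.$$
By (F1) and Lemma 1, this defines a bijection $H_1/G_1\to H_2/G_2$. The relation is closed and matches bounded sets with bounded sets, so the bijection is a homeomorphism. It preserves $|v|$ and commutes with $v\mapsto-v$.

Over fixed base points, it is the isometry given by the common tangent cone. So it also preserves $\max_{g\in G_x}\langle gv,w\rangle$ for horizontal vectors $v,w$ at $x$.

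**Subgradients, identifiability and condition (ii).** Proximal subgradients of an invariant function are horizontal, because the function is constant on orbits. Suppose (10) holds for $f_1$ at $(x_1,v_1)$, and increase $\rho$ so that $|v_1|/\rho\le\varepsilon/4$. Let $(x_2,v_2)$ correspond to $(x_1,v_1)$, and put $c_i=x_i+v_i/\rho$. Then $\pi_1(c_1)=\pi_2(c_2)$, and the right side of (10) equals
$$f_i(x_i)+\frac{|v_i|^2}{2\rho}-\frac\rho2|x'-c_i|^2 .$$

Given $x_2'$ with $|x_2'-x_2|<\varepsilon/2$, choose $x_1'$ over $\pi_2(x_2')$ nearest to $c_1$. Then $|x_1'-c_1|\le|x_2'-c_2|$, and hence $|x_1'-x_1|<\varepsilon$. Applying (10) at $x_1'$ proves (10) for $f_2$ at $(x_2,v_2)$, with constants $\rho$ and $\varepsilon/2$.

Thus proximal subgradients correspond, with controlled constants. The projections $H_i\to H_i/G_i$ are open, so convergent sequences lift with any prescribed limit over their limit point. Therefore subgradients correspond, and both identifiability and prox-regularity transfer. This proves statement 2.

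**Conditions (iii) and (iv).** Assume (i) and (ii) on both sides, and drop the index $i$. The normal vectors of $A$ are the proximal subgradients of its indicator function, so the two normal bundles correspond near the orbits of $\bar x_1,\bar x_2$. If $\nu_{\bar x}A=0$, then $f$ is $C^p$ near $\bar x$ on both sides and there is nothing to prove.

Otherwise, on the normal bundle define
$$s(x,w)=\sup\{\langle v,w\rangle:v\in\partial_Pf(x)\},\qquad \sup\emptyset=-\infty .$$
The set $\partial_Pf(x)$ is $G_x$-invariant, so $s$ takes equal values at corresponding pairs. It remains to express (iii) and (iv) in terms of $s$.

For $x\in A$ near $\bar x$, the set $\partial_Pf(x)$ is convex and lies in $\nabla(f|_A)(x)+\nu_xA$. By (ii), $\partial f(\bar x)=\partial_Pf(\bar x)$. So (iii) is equivalent to
$$s(\bar x,w)+s(\bar x,-w)>0\qquad\text{for all nonzero }w\in\nu_{\bar x}A .$$

We claim that (iv) is equivalent to lower semicontinuity of $s$ at every point $(\bar x,w)$ of the normal bundle. Outer semicontinuity of $\partial f|_A$ is automatic, because $f|_A$ is continuous. By (ii), inner semicontinuity of $\partial f|_A$ at $\bar x$ is equivalent to that of $\partial_Pf|_A$. The latter clearly implies lower semicontinuity of $s$.

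Suppose instead that inner semicontinuity fails. Then there are $v\in\partial f(\bar x)$, $\eta>0$ and $x_n\to\bar x$ in $A$ with
$$\operatorname{dist}(v,\partial_Pf(x_n))\ge2\eta .$$
Choose $v_n\in\nabla(f|_A)(x_n)+\nu_{x_n}A$ converging to $v$. For large $n$, separation within this affine space gives unit vectors $w_n\in\nu_{x_n}A$ with
$$s(x_n,w_n)\le\langle v_n,w_n\rangle-\eta .$$
Along a subsequence $w_n\to w$, and then
$$\liminf s(x_n,w_n)\le\langle v,w\rangle-\eta<s(\bar x,w).$$
This proves the claim. Hence (iii) and (iv) transfer, and statement 3 follows. ∎

**Singular values.** Take $V_1=\mathbb R^m$ with the signed permutations, and $V_2=\mathbb R^{n\times m}$, $n\ge m$, with $O(n)\times O(m)$. By von Neumann's trace inequality, the singular value map identifies the two orbit spaces isometrically. The locally invariant functions and sets of [DDL] agree near the base point with globally invariant ones, obtained by composing with the map that sorts absolute values. So Corollary D gives the transfer of $C^p$ partial smoothness for singular values, in both directions and for every $p\ge2$.
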